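\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vnull}{\mathbf{0}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Kn}{\mathcal{K}^n}
\newcommand{\Kon}{\mathcal{K}_o^n}
\newcommand{\Kgn}{\mathcal{K}_c^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\vol}{vol}
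\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sur}{F}
\DeclareMathOperator{\lE}{g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Minkowski's second theorem for centered bodies]{The sharp upper bound in Minkowski's second theorem for centered convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Successive minima, centroid, Ehrhart's conjecture, volume, surface area, lattice surface area}
\subjclass[2020]{52C07, 11H06, 52A40, 52B20}

\begin{abstract}
If a convex body in $\R^n$ has its centroid at the origin, then the product of its volume and its successive minima with respect to $\Z^n$ is at most $(n+1)^n/n!$. We prove this conjecture of Henk, Henze and Hern\'andez Cifre and determine all equality cases. It contains Ehrhart's volume conjecture, whose recent analytic solution is not used in our elementary proof. We also obtain a version without any condition on the centroid, prove a conjecture of the same authors on the surface area, and find the optimal upper bound for the lattice surface area of centered rational polytopes.
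\end{abstract}

\maketitle

\section{Introduction}

We write $\Kn$ for the family of convex bodies in $\R^n$, that is, of compact convex sets with interior points. The subfamily $\Kon$ consists of the bodies with $K=-K$, and $\Kgn$ consists of the \emph{centered} bodies, whose centroid is the origin. Volume and surface area are denoted by $\vol(K)$ and $\sur(K)$, and $\D K=K-K$ is the difference body. The symbols $\inte$, $\conv$, $\pos$ and $\lin$ stand for the interior and for the convex, positive and linear hull, and $\ve_1,\dots,\ve_n$ is the standard basis. Background on convex bodies and lattices can be found in \cite{GL,Schneider}.

Let $\Lambda\subset\R^n$ be a lattice of rank $n$ and let $\vnull\in\inte K$. The successive minima of $K$ are the numbers
\[
\lambda_i(K,\Lambda)=\min\{\lambda>0:\dim\lin(\lambda K\cap\Lambda)\geq i\},\qquad 1\leq i\leq n.
\]
For $K\in\Kon$ they determine the volume up to a factor $n!$, by Minkowski's second theorem:
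\begin{equation}\label{eq:minkowski}
\frac{2^n}{n!}\prod_{i=1}^n\frac1{\lambda_i(K,\Lambda)}\leq\frac{\vol(K)}{\det\Lambda}\leq 2^n\prod_{i=1}^n\frac1{\lambda_i(K,\Lambda)}.
\end{equation}

Henk, Henze and Hern\'andez Cifre \cite{HHH} asked for the analogue of \eqref{eq:minkowski} in the class $\Kgn$. Their main theorem is the lower bound, with the optimal constant $(n+1)/n!$. For the upper bound they conjectured the constant $(n+1)^n/n!$, which is the volume of the centered simplex
\[
T_n=\{\vx\in\R^n: x_1,\dots,x_n\geq-1,\ x_1+\dots+x_n\leq1\},
\]
and they confirmed it for $n=2$ and for simplices. The problem is also posed in the survey \cite[Sect.~3]{AH}.

If every $\lambda_i$ is replaced by $\lambda_1$, the conjectured bound becomes Ehrhart's volume conjecture \cite{Ehrhart}. After partial results in \cite{BB,NP}, Ehrhart's inequality was proved in 2026 by OpenAI \cite{OpenAI} with methods of complex analysis (see also \cite{Manuscript}), and Liu \cite{Liu} settled its equality case. For the product of all minima, the known constants have remained exponentially too large. Symmetrization gives $4^n$ \cite{HHH,MP}, and $4^n\mathrm e^{-cn}$ with an absolute constant $c>0$ by \cite{CHMT,KL}. Combining \cite{OpenAI} with the inequality of Rogers and Chabauty (see \cite[Sect.~18]{GL}) for the star body $K\cup(-K)$ gives $2^{(n-1)/2}(n+1)^n/n!$. Our main result is the full conjecture, together with its equality case.

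\begin{theorem}\label{thm:main}
For every $K\in\Kgn$ and every lattice $\Lambda$ of rank $n$,
\begin{equation}\label{eq:main}
\frac{\vol(K)}{\det\Lambda}\leq\frac{(n+1)^n}{n!}\prod_{i=1}^n\frac1{\lambda_i(K,\Lambda)}.
\end{equation}
The two sides are equal if and only if $K=\mu BT_n$ for some $\mu>0$ and some matrix $B$ with $\Lambda=B\Z^n$.
\end{theorem}

So an extremal body has all its minima equal, unlike in the upper bound of \eqref{eq:minkowski}, which is attained by all coordinate boxes. We deduce \eqref{eq:main} from a stronger inequality, which can be attained for any values of the minima and needs no condition on the centroid. Define the \emph{positive minima} by
\[
\lambda_i^+(K,\Lambda)=\min\{\lambda>0:\pos(\lambda K\cap\Lambda)\text{ contains an $i$-dimensional subspace}\}.
\]
Then $\lambda_i^+(K,\Lambda)\geq\lambda_i(K,\Lambda)$, and the two agree for $K\in\Kon$.

\begin{theorem}\label{thm:caps}
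Let $K\in\Kn$ with $\vnull\in\inte K$, let $\Lambda$ be a lattice of rank $n$, and put $\lambda_i^+=\lambda_i^+(K,\Lambda)$.
\begin{enumerate}[i)]
\item There is a vector $\vu\in\R^n$ such that for all $t\geq-n$
\[
\frac{\vol\bigl(\{\vx\in K:\ip{\vu}{\vx}\leq t\}\bigr)}{\det\Lambda}\leq\frac{(n+t)^n}{n!}\prod_{i=1}^n\frac1{\lambda_i^+}.
\]
\item If $K\in\Kgn$, then
\[
\frac{\vol(K)}{\det\Lambda}\leq\frac{(n+1)^n}{n!}\prod_{i=1}^n\frac1{\lambda_i^+}.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:caps} is proved in Section~\ref{s:volume}, and the equality case of Theorem~\ref{thm:main} in Section~\ref{s:equality}. The results of \cite{OpenAI,Liu} are not used, but several ideas are borrowed. As in \cite{OpenAI}, and before that in Fujita's volume bound for Fano manifolds \cite{Fujita}, we count Laurent polynomials that vanish to high order at a point. We work in characteristic $2$, where the vanishing order is controlled by the group ring argument that Olson \cite{Olson} used for zero-sum sequences. The orders are recorded in a concave function, a variant of the concave transform of Boucksom and Chen \cite{BC} with one argument for each distinct minimum. The minima enter through the triangular map familiar from classical proofs of \eqref{eq:minkowski} (see \cite{Davenport,Siegel}). In the equality case, the new point is that all minima coincide. From there we follow Liu's route through pyramids and Haj\'os's theorem.

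The paper \cite{HHH} also studies two functionals other than the volume. For $K\in\Kon$, Henk \cite{Henk} had shown $\sur(K)/\vol(K)>\lambda_n(K,\Z^n)$. It is conjectured in \cite[Sect.~3]{HHH}, and proved there for $n=2$, that $\sur(K)/\vol(K)$ is at least the Euclidean norm of the vector of all minima. In Section~\ref{s:surface} we prove this, without assuming symmetry.

\begin{theorem}\label{thm:surface}
Let $n\geq2$ and $K\in\Kn$. Then
\[
\frac{\sur(K)}{\vol(K)}>2\Bigl(\sum_{i=1}^n\lambda_i(\D K,\Z^n)^2\Bigr)^{1/2},
\]
and the factor $2$ cannot be increased. For $K\in\Kon$ the right hand side equals $\bigl(\sum_{i=1}^n\lambda_i(K,\Z^n)^2\bigr)^{1/2}$.
\end{theorem}

The second functional is the lattice surface area of a rational polytope $P\in\Kn$. If $F_1,\dots,F_m$ are the facets of $P$ and $\va_1,\dots,\va_m\in\Z^n$ their primitive outer normals, it is given by
\[
\lE_{n-1}(P)=\frac12\sum_{j=1}^m\frac{\vol_{n-1}(F_j)}{\|\va_j\|}.
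\]
Let $\sigma_{n-1}$ be the elementary symmetric polynomial of degree $n-1$ in $n$ variables.

\begin{theorem}\label{thm:lattice}
Let $n\geq2$, let $P\in\Kgn$ be a rational polytope, and put $\lambda_i=\lambda_i(P,\Z^n)$. Then
\[
\lE_{n-1}(P)\leq\frac{(n+1)^n}{2\,n!}\,\sigma_{n-1}\Bigl(\frac1{\lambda_1},\dots,\frac1{\lambda_n}\Bigr),
\]
with equality if and only if $P$ is a multiple of a unimodular image of $T_n$.
\end{theorem}

In \cite{HHH} this inequality appears with the constant $4^nn/2$. Its sharp counterpart for $P\in\Kon$ is due to Henk, Sch\"urmann and Wills \cite{HSW}. The proof of Theorem~\ref{thm:lattice}, given in Section~\ref{s:lattice}, relies on the positive minima.

\section{Volume bounds}\label{s:volume}

After a linear map we may take $\Lambda=\Z^n$, and we omit the lattice from the notation. Throughout this section $K\in\Kn$ and $\vnull\in\inte K$.

Consider a flag of subspaces $\{\vnull\}=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_s=\R^n$, and put $d_j=\dim V_j-\dim V_{j-1}$. Choose a basis of $\R^n$, not necessarily rational, such that every $V_j$ is spanned by an initial segment of it. Let $C$ consist of $\vnull$ and all vectors whose last non-zero coordinate in this basis is positive. We call $C$ an \emph{order cone} for the flag. It defines a translation invariant total order on $\R^n$, in which $\vx$ precedes $\vy$ if $\vy-\vx\in C$. Moreover,
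\begin{equation}\label{eq:face}
\vx,\vy\in C,\quad \vx+\vy\in V_j\quad\Longrightarrow\quad\vx,\vy\in V_j\qquad(0\leq j\leq s).
\end{equation}
The last coordinate function $\xi_j$ of $V_j$ is the $j$-th \emph{leading form} of $C$. It vanishes on $V_{j-1}$, and
\[
\{\vx\in V_j:\xi_j(\vx)>0\}\subseteq C\cap V_j\subseteq\{\vx\in V_j:\xi_j(\vx)\geq0\}.
\]
Any non-zero linear forms $\xi_j$ on $V_j$ vanishing on $V_{j-1}$, $1\leq j\leq s$, are the leading forms of some order cone.

The lattice enters only through numbers $0<\rho_1<\dots<\rho_s$ with
\begin{equation}\label{eq:adm}
\inte(\rho_jK)\cap\Z^n\cap C\cap V_j\subseteq V_{j-1},\qquad1\leq j\leq s.
\end{equation}

\begin{lemma}\label{lem:flags}\
\begin{enumerate}[i)]
\item Let $\rho_1<\dots<\rho_s$ be the distinct values of the $\lambda_i(K)$, and let $V_j=\lin(\rho_jK\cap\Z^n)$. Then \eqref{eq:adm} holds for every order cone.
\item Let $\rho_1<\dots<\rho_s$ be the distinct values of the $\lambda_i^+(K)$, and let $V_j$ be the largest subspace in $\pos(\rho_jK\cap\Z^n)$. Then \eqref{eq:adm} holds for some order cone.
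\end{enumerate}
In both cases $d_j$ is the multiplicity of the value $\rho_j$.
\end{lemma}

\begin{proof}
The last claim follows from the definitions. For $\lambda$ slightly smaller than $\rho_j$ we have $\inte(\rho_jK)\cap\Z^n=\lambda K\cap\Z^n$. In case i) this set lies in $V_{j-1}$. In case ii) its positive hull $Q_j$ is a polyhedral cone whose largest subspace is $V_{j-1}$. Among the linear forms vanishing on $V_{j-1}$, those that are negative on $Q_j\setminus V_{j-1}$ therefore form a non-empty open set. Pick one that is not identically zero on $V_j$, and take its restriction as $\xi_j$. Then $Q_j\cap C\cap V_j\subseteq V_{j-1}$.
\end{proof}

From now on we fix a flag, an order cone and numbers $\rho_j$ satisfying \eqref{eq:adm}. Let $R=\mathbb F_2[X_1^{\pm1},\dots,X_n^{\pm1}]$, with monomials $X^{\vz}$, $\vz\in\Z^n$, and let $\supp f$ be the set of exponents occurring in $f\in R$. Let $I$ be the ideal generated by $X_1-1,\dots,X_n-1$. For $f\neq0$ we put $\ord f=\max\{k:f\in I^k\}$, the vanishing order of $f$ at $(1,\dots,1)$. We have $\ord(fg)\geq\ord f+\ord g$, $\ord(X^{\vz}f)=\ord f$, and
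\begin{equation}\label{eq:jets}
\dim_{\mathbb F_2}R/I^{k+1}=\binom{n+k}{n}.
\end{equation}
Let $\M=\{f\in R:\vnull\in\supp f\subseteq C\}$. By \eqref{eq:face}, for $f,g\in\M$ we have $fg\in\M$ and
\begin{equation}\label{eq:supp}
\supp(fg)\cap V_j\subseteq(\supp f\cap V_j)+(\supp g\cap V_j).
\end{equation}
For compact convex sets $A_1,\dots,A_s$ containing the origin we define
\[
\omega(A_1,\dots,A_s)=\sup\Bigl\{\frac{\ord f}{r}:f\in\M,\ r>0,\ \supp f\cap V_j\subseteq rA_j\text{ for all }j\Bigr\}.
\]
The choice $f=1$ shows that $\omega\geq0$. It is clear that $\omega(tA_1,\dots,tA_s)=t\,\omega(A_1,\dots,A_s)$ for $t>0$, and that
\begin{equation}\label{eq:mono}
\omega(A_1,\dots,A_s)\leq\omega(B_1,\dots,B_s)\quad\text{if }A_j\cap V_j\cap C\subseteq B_j\text{ for all }j.
\end{equation}

\begin{lemma}\label{lem:omega}\
\begin{enumerate}[i)]
\item $\omega(A_1+B_1,\dots,A_s+B_s)\geq\omega(A_1,\dots,A_s)+\omega(B_1,\dots,B_s)$.
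\item $\omega(\rho_1K,\dots,\rho_sK)\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
i): Let $(f,r)$ and $(g,r')$ be pairs allowed for the $A_j$ and for the $B_j$, respectively. For $N>0$ put $h=f^{\lfloor N/r\rfloor}g^{\lfloor N/r'\rfloor}\in\M$. The sets are convex and contain $\vnull$, so \eqref{eq:supp} gives $\supp h\cap V_j\subseteq N(A_j+B_j)$. Hence the left hand side is at least
\[
\frac{\lfloor N/r\rfloor\ord f+\lfloor N/r'\rfloor\ord g}{N},
\]
which tends to $\ord f/r+\ord g/r'$ as $N\to\infty$.

ii): Let $f\in\M$ with $\supp f\cap V_j\subseteq r\rho_jK$ for all $j$. Let $q$ be a power of $2$ and let $k=\lceil q/r\rceil-1$. Since $kr<q$, we get from \eqref{eq:supp} that
\[
\supp f^k\cap V_j\subseteq\inte(q\rho_jK)\cap C,\qquad1\leq j\leq s.
\]
Every non-zero $\vz\in\Z^n$ lies in some $V_j\setminus V_{j-1}$, and then $q\vz\notin\supp f^k$ by \eqref{eq:adm}. Thus $\supp f^k\cap q\Z^n=\{\vnull\}$, and the image of $f^k$ in the group ring $\mathbb F_2[\Z^n/q\Z^n]=R/J$ is not zero. Here $J$ is generated by the elements $X_i^q-1=(X_i-1)^q$, so $I^{n(q-1)+1}\subseteq J$. It follows that $k\ord f\leq n(q-1)$. Dividing by $q$ and letting $q\to\infty$ yields $\ord f/r\leq n$.
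\end{proof}

\begin{lemma}\label{lem:support}
There are affine functions $\ell_1,\dots,\ell_s$ on $\R^n$, non-negative on $K$, such that $\sum_j\rho_j\ell_j(\vnull)\leq n$ and
\begin{equation}\label{eq:support}
\omega\bigl(r_1(K-\vy_1),\dots,r_s(K-\vy_s)\bigr)\leq\sum_{j=1}^sr_j\ell_j(\vy_j)
\end{equation}
for all $r_1,\dots,r_s\geq0$ and all $\vy_1,\dots,\vy_s\in K$.
\end{lemma}

\begin{proof}
Let $\widehat K=\{(r,r\vy):r\geq0,\ \vy\in K\}$. On the convex cone $\widehat K^s$ consider
\[
W\bigl((r_1,\vw_1),\dots,(r_s,\vw_s)\bigr)=\omega(r_1K-\vw_1,\dots,r_sK-\vw_s).
\]
This function is non-negative and positively homogeneous. It is finite by \eqref{eq:mono} and Lemma~\ref{lem:omega}~ii), and concave by Lemma~\ref{lem:omega}~i). The point $((\rho_1,\vnull),\dots,(\rho_s,\vnull))$ is interior to $\widehat K^s$, so some linear function $\sum_jL_j(r_j,\vw_j)$ agrees with $W$ at this point and is at least $W$ on $\widehat K^s$. Put $\ell_j(\vy)=L_j(1,\vy)$. Then \eqref{eq:support} holds, and $\sum_j\rho_j\ell_j(\vnull)\leq n$ by Lemma~\ref{lem:omega}~ii). Taking all but one of the $r_j$ equal to zero in \eqref{eq:support} shows that $\ell_j\geq0$ on $K$.
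\end{proof}

Next we bound $\omega$ from below. Let $0=r_0<r_1<\dots<r_s$ and $\delta_i=r_i-r_{i-1}$. For $1\leq i\leq s$ and $\vx\in K$, let $\vc_i(\vx)$ be a point of the section $K\cap(\vx+V_{i-1})$ which is a Borel function of the class $\vx+V_{i-1}\in\R^n/V_{i-1}$. We put
\begin{equation}\label{eq:y}
\vy_j(\vx)=\frac1{r_j}\sum_{i=1}^j\delta_i\vc_i(\vx)\in K\cap(\vx+V_{j-1}).
\end{equation}
In particular, $\vy_1(\vx)=\vx$. By $\Pro$ and $\E$ we denote probability and expectation for the uniform distribution on $K$.

\begin{lemma}\label{lem:count}
Let $h:K\to[0,\infty)$ be a Borel function with
\[
h(\vx)\geq\omega\bigl(r_1(K-\vy_1(\vx)),\dots,r_s(K-\vy_s(\vx))\bigr)\quad\text{for all }\vx\in K,
\]
and define $\tau>0$ by $\tau^n=n!\vol(K)\prod_jr_j^{d_j}$. Then $\Pro(h\leq t)\leq(t/\tau)^n$ for all $t\geq0$. Consequently
\[
\E h\geq\frac n{n+1}\,\tau,
\]
and equality forces $\Pro(h\leq t)=(t/\tau)^n$ for $0\leq t\leq\tau$.
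\end{lemma}

\begin{proof}
Let $\Phi=\sum_{i=1}^s\delta_i\vc_i$. Using the basis that defines $C$, split $\vx$ into blocks $\vx^1,\dots,\vx^s$ of sizes $d_1,\dots,d_s$. For $i\leq j$ the $j$-th block of $\vc_i(\vx)$ is $\vx^j$, and for $i>j$ it depends only on $\vx^{j+1},\dots,\vx^s$. Hence
\[
\Phi(\vx)^j=r_j\vx^j+\gamma_j(\vx^{j+1},\dots,\vx^s)
\]
with Borel maps $\gamma_j$, which we extend by zero where they are not defined. So $\Phi$ is the restriction of a Borel bijection of $\R^n$ with Borel inverse, and by Fubini's theorem it multiplies volumes by $\prod_jr_j^{d_j}$.

If $\vx,\vx'\in K$ and $\Phi(\vx')-\Phi(\vx)\in V_j$, then the triangular form gives $\vx'-\vx\in V_j$. In this case $\vc_i(\vx')=\vc_i(\vx)$ for $i>j$, and so
\begin{equation}\label{eq:diff}
\Phi(\vx')-\Phi(\vx)=r_j\bigl(\vy_j(\vx')-\vy_j(\vx)\bigr)\in r_j\bigl(K-\vy_j(\vx)\bigr).
\end{equation}

The first claim says that the bounded set $\Omega=\Phi(\{h\leq t\})$ has volume at most $t^n/n!$. Suppose instead that $\vol(\Omega)>t_1^n/n!$ for some $t_1>t$. For large $N$ and $k=\lfloor t_1N\rfloor$ we then have $\vol(N\Omega)>\binom{n+k}n$. Averaging over translations, we find a translate $N\Omega+\va$ with more than $\binom{n+k}n$ lattice points. By \eqref{eq:jets} there is a non-zero $f\in I^{k+1}$ whose support lies in this translate.

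Let $\vz=N\Phi(\vx)+\va$, with $h(\vx)\leq t$, be the first point of $\supp f$ in the order given by $C$. Then $g=X^{-\vz}f\in\M$, and every point of $\supp g$ has the form $N(\Phi(\vx')-\Phi(\vx))$ with $\vx'\in K$. By \eqref{eq:diff},
\[
\supp g\cap V_j\subseteq Nr_j\bigl(K-\vy_j(\vx)\bigr),\qquad1\leq j\leq s.
\]
Therefore $h(\vx)\geq\ord g/N\geq(k+1)/N>t_1$, a contradiction.

The remaining claims follow from
\[
\E h=\int_0^\infty\Pro(h>t)\,\dd t\geq\int_0^\tau\bigl(1-(t/\tau)^n\bigr)\,\dd t=\frac n{n+1}\,\tau
\]
and the right continuity of distribution functions.
\end{proof}

We now choose the maps $\vc_i$. With the functions of Lemma~\ref{lem:support}, put
\[
\eta_i=\ell_i+\dots+\ell_s,\qquad\varphi_i(\vx)=\min\{\eta_i(\vy):\vy\in K\cap(\vx+V_{i-1})\},
\]
and let $\vc_i(\vx)$ be a point at which this minimum is attained. A Borel choice exists by the measurable maximum theorem \cite[Thm.~18.19]{AB}. By \eqref{eq:y}, and because $\varphi_i\leq\eta_i$ on $K$,
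\begin{equation}\label{eq:chain}
\sum_{j=1}^sr_j\ell_j\bigl(\vy_j(\vx)\bigr)=\sum_{i=1}^s\delta_i\varphi_i(\vx)\leq\sum_{i=1}^s\delta_i\eta_i(\vx)=\sum_{j=1}^sr_j\ell_j(\vx).
\end{equation}
In view of \eqref{eq:support}, Lemma~\ref{lem:count} applies to $h=\sum_i\delta_i\varphi_i$ and to every larger Borel function.

\begin{proof}[Proof of Theorem~\ref{thm:caps} and of inequality \eqref{eq:main}]
Take the data of Lemma \ref{lem:flags}~ii) and $r_j=\rho_j$, so that $\tau^n=n!\vol(K)\prod_i\lambda_i^+$. By Lemma~\ref{lem:support} there is a vector $\vu$, given by the linear part of $\sum_j\rho_j\ell_j$, with $\sum_j\rho_j\ell_j(\vx)\leq n+\ip{\vu}{\vx}$. By \eqref{eq:chain} we may use $h(\vx)=n+\ip{\vu}{\vx}$ in Lemma~\ref{lem:count}, and this gives i). If $K$ is centered, then $\E h=n$. Hence $\tau\leq n+1$, which is ii). Finally, \eqref{eq:main} follows from $\lambda_i^+\geq\lambda_i$.
\end{proof}

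\begin{example}
Let $0<\mu_1\leq\dots\leq\mu_n$ and $K=\diag(\mu_1^{-1},\dots,\mu_n^{-1})T_n$. The body $\mu_iK$ contains $\pm\ve_1,\dots,\pm\ve_i$. For $\lambda<\mu_i$, all lattice points of $\lambda K$ satisfy $x_i,\dots,x_n\geq0$. Hence $\lambda_i^+(K)=\mu_i$, and Theorem~\ref{thm:caps}~ii) holds with equality. Since ii) was derived from i), the constant in i) is optimal as well.
\end{example}

\section{The equality case}\label{s:equality}

The simplex $T_n$ contains $\ve_1,\dots,\ve_n$ and has no non-zero lattice point in its interior. So all its minima are $1$, and the bodies listed in Theorem~\ref{thm:main} attain equality.

For the converse, let $K\in\Kgn$ attain equality in \eqref{eq:main}, again with $\Lambda=\Z^n$. We use the flag and the numbers $\rho_j$ of Lemma~\ref{lem:flags}~i), so the order cone is at our disposal. For a given order cone with leading forms $\xi_1,\dots,\xi_s$, let $\ell_1,\dots,\ell_s$ be as in Lemma~\ref{lem:support} and put $\ell=\sum_j\rho_j\ell_j$.

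\begin{lemma}\label{lem:structure}
For every order cone the following holds.
\begin{enumerate}[i)]
\item $\rho_j\ell_j(\vnull)=d_j$, and $\ell_j$ is constant along $V_{j-1}$, for $1\leq j\leq s$.
\item $K$ is a pyramid with base $K\cap\{\ell=n+1\}$ and an apex $\vv$ with $\ell(\vv)=0$. The apex maximizes $\xi_s$ on $K$.
\item If $\vp\in K$ satisfies $\xi_1(\vx-\vp)<0$ for all $\vx\in K\cap(\vp+V_1)$ with $\vx\neq\vp$, then $\ell_1(\vp)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
i): By assumption, $n!\vol(K)\prod_j\rho_j^{d_j}=(n+1)^n$. As $K$ is centered, \eqref{eq:chain} and Lemma~\ref{lem:count} give, for all $0<r_1<\dots<r_s$,
\[
\sum_{j=1}^sr_j\ell_j(\vnull)=\E\sum_{i=1}^s\delta_i\eta_i\geq\E\sum_{i=1}^s\delta_i\varphi_i\geq n\prod_{j=1}^s\Bigl(\frac{r_j}{\rho_j}\Bigr)^{d_j/n}.
\]
At $(r_1,\dots,r_s)=(\rho_1,\dots,\rho_s)$ the left hand side is at most $n$, so equality holds throughout. Comparing the partial derivatives of the outer terms at this point, we get $\ell_j(\vnull)=d_j/\rho_j$. We also get $\varphi_i=\eta_i$ almost everywhere on $K$. This forces $\eta_i$ to be constant along $V_{i-1}$, since otherwise $\varphi_i<\eta_i$ on $\inte K$. The same is then true for $\ell_i=\eta_i-\eta_{i+1}$, where $\eta_{s+1}=0$.

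ii): From now on $r_j=\rho_j$. The function $h=\ell$ attains equality in Lemma~\ref{lem:count}, with $\tau=n+1$. Thus $\ell(K)=[0,n+1]$ and $\Pro(\ell\leq\theta(n+1))=\theta^n$ for $0\leq\theta\leq1$. Let $\vv\in K$ with $\ell(\vv)=0$. For $0<\theta\leq1$, the convex body $\vv+\theta(K-\vv)$ is contained in $K\cap\{\ell\leq\theta(n+1)\}$ and has the same volume, so the two coincide. This shows that $K$ is a pyramid as described.

Suppose that $\vv$ does not maximize $\xi_s$. Then $\rho_s(K-\vv)$ contains a rational point $\vz/N$, where $\vz\in\Z^n$, $N\in\N$ and $\xi_s(\vz)>0$. We have $1+X^{\vz}\in\M\cap I$ and $\vz\notin V_{s-1}$. Therefore
\[
\omega\bigl(\rho_1(K-\vv),\dots,\rho_s(K-\vv)\bigr)\geq1/N>0=\ell(\vv),
\]
which contradicts \eqref{eq:support}.

iii): Suppose $\ell_1(\vp)>0$, and choose $\e>0$ with $\e\ell_1(\vnull)<\ell_1(\vp)$. There is an open neighborhood $U$ of $\vp$ in $K$ such that all $\vx\in U$ satisfy
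\[
\e\ell_1(\vnull)<\ell_1(\vx)\quad\text{and}\quad(K-\vx)\cap V_1\cap C\subseteq\e K.
\]
Indeed, if the inclusion failed along a sequence tending to $\vp$, compactness would give $\vw\in V_1\setminus\{\vnull\}$ with $\vp+\vw\in K$ and $\xi_1(\vw)\geq0$.

Recall that $\vy_1(\vx)=\vx$, and note that $\ell_j(\vy_j(\vx))=\ell_j(\vx)$ by i). For $\vx\in U$, \eqref{eq:mono} allows us to replace the first argument $\rho_1(K-\vx)$ of $\omega$ by $\e\rho_1K$, and then \eqref{eq:support} gives
\[
\omega\bigl(\rho_1(K-\vy_1(\vx)),\dots,\rho_s(K-\vy_s(\vx))\bigr)\leq\e\rho_1\ell_1(\vnull)+\sum_{j=2}^s\rho_j\ell_j(\vx)<\ell(\vx).
\]
Let $h$ be the middle expression on $U$, and let $h=\ell$ on $K\setminus U$. Since $U$ has positive volume, $\E h<\E\ell=n$. This contradicts Lemma~\ref{lem:count}.
\end{proof}

\begin{lemma}\label{lem:equal}
All successive minima of $K$ are equal, that is, $s=1$.
\end{lemma}

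\begin{proof}
Assume $s\geq2$ and write $d=d_1$. Let $\pi$ be the orthogonal projection onto $V_1^\perp$ and let $\bar K=\pi(K)$. For $\vx\in\bar K$ we call $K\cap(\vx+V_1)$ the fibre over $\vx$ and denote its $d$-dimensional volume by $\psi(\vx)$. The function $\psi$ is upper semicontinuous on $\bar K$.

Almost every linear form has a unique maximizer on a given compact convex set, because the support function is differentiable almost everywhere. So we can choose $\xi_1$ with a unique maximizer on each fibre over a countable dense subset of $\bar K$. Take any order cone with this first leading form. By Lemma~\ref{lem:structure}~iii) and compactness, $G=K\cap\{\ell_1=0\}$ satisfies $\pi(G)=\bar K$.

By Lemma~\ref{lem:structure}~i), the function $\bar\ell=\ell-\rho_1\ell_1$ is constant along $V_1$, and $\bar\ell(\vnull)=n-d$. At the apex $\vv$ of $K$ all $\ell_j$ vanish. Hence every other point of $G$ lies on a segment from $\vv$ to a point of the base at which $\ell_1=0$, and thus $\bar\ell=n+1$. It follows that $\bar K$ is a pyramid with apex $\bar\vv=\pi(\vv)$ and base $\bar B=\bar K\cap\{\bar\ell=n+1\}$. We claim that
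\begin{equation}\label{eq:psi}
\psi=0\text{ on }\bar B\quad\text{and}\quad\psi(\bar\vv)>0.
\end{equation}

Since $\ell\leq n+1$ on $K$, the function $\ell_1$ vanishes on every fibre over $\bar B$. It is not constant along $V_1$, because $\ell_1(\vnull)>0$ and $G$ meets $V_1$. So these fibres have dimension less than $d$, which is the first claim.

For $\vw\in\bar B$ and $0\leq t<1$ put
\[
\chi_{\vw}(t)=(1-t)^{-d}\,\psi\bigl(\bar\vv+t(\vw-\bar\vv)\bigr).
\]
This is non-decreasing in $t$: by convexity, for $t<t'$ the fibre with parameter $t'$ contains a copy of the fibre with parameter $t$, scaled by $(1-t')/(1-t)$. Let $t_0=(n-d)/(n+1)$. In the coordinates $(t,\vw)$ on $\bar K$ we have $\bar\ell=(n+1)t$, and the identity $\E\bar\ell=n-d$ becomes
\[
\int_{\bar B}\int_0^1(t-t_0)\,\chi_{\vw}(t)\,t^{n-d-1}(1-t)^d\,\dd t\,\dd\vw=0.
\]
(For $n-d=1$ the base is a single point of mass one.) As $\int_0^1(t-t_0)t^{n-d-1}(1-t)^d\,\dd t=0$, we may replace $\chi_{\vw}(t)$ by $\chi_{\vw}(t)-\chi_{\vw}(t_0)$, and then the integrand is non-negative. Hence $\chi_{\vw}$ is constant on $(0,1)$ for almost all $\vw$. For such a $\vw$ in the relative interior of $\bar B$ the constant is positive. Letting $t\to0$, we get $\psi(\bar\vv)>0$ from the semicontinuity of $\psi$. This proves \eqref{eq:psi}.

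By \eqref{eq:psi}, $\bar\vv$ is the only extreme point of $\bar K$ at which $\psi$ is positive. This description does not involve the order cone. On the other hand, $\xi_s$ vanishes on $V_1$, so $\bar\vv$ maximizes $\xi_s$ on $\bar K$ by Lemma~\ref{lem:structure}~ii). Repeating the argument with $-\xi_s$ in place of $\xi_s$ shows that the same point also minimizes $\xi_s$. Then $\xi_s$ is constant on $K$, which is impossible.
\end{proof}

It remains to identify the body and the lattice. For the latter we repeat Liu's short argument \cite{Liu}, which rests on the following solution of Minkowski's problem on cube tilings.

\begin{theorem}[Haj\'os, \cite{Hajos}]\label{thm:hajos}
Let $\Gamma\subset\R^n$ be a lattice of determinant $1$ with $\Gamma\cap(-1,1)^n=\{\vnull\}$. After a permutation of the coordinates, $\Gamma$ has a basis $\vb_1,\dots,\vb_n$ with $\vb_k\in\ve_k+\lin\{\ve_1,\dots,\ve_{k-1}\}$ for all $k$.
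\end{theorem}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:equal} and scaling, we may assume that all minima of $K$ equal $1$. Now $\xi_s=\xi_1$ is an arbitrary non-zero linear form, so by Lemma~\ref{lem:structure}~ii) every exposed point $\vv$ of $K$ is the apex of a representation of $K$ as a pyramid. In particular, some affine function vanishes at all exposed points except $\vv$. Thus the exposed points are affinely independent. Since $K$ is their closed convex hull, it is a simplex.

Being centered and of the same volume as $T_n$, this simplex is $K=BT_n$ with $|\det B|=1$. The lattice $\Gamma=B^{-1}\Z^n$ has determinant $1$ and no non-zero point in $\inte T_n$. If $\vx\in(-1,1)^n$, then one of $\pm\vx$ has a non-positive coordinate sum and lies in $\inte T_n$. So Theorem~\ref{thm:hajos} applies. As $T_n$ is invariant under permutations of the coordinates, we may assume that $\Gamma$ has a basis as described there.

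Suppose that $\ve_1,\dots,\ve_{k-1}\in\Gamma$. Subtracting integral multiples of these vectors, we bring the first $k-1$ coordinates of $\vb_k$ into $(-1,0]$. If one of them is not zero, then $\vb_k\in\inte T_n$, which is excluded. Hence $\ve_k\in\Gamma$. By induction $\Gamma=\Z^n$, and so $B\Z^n=\Z^n$.
\end{proof}

\section{A lower bound for the surface area}\label{s:surface}

In this section $\lambda_i=\lambda_i(\D K,\Z^n)$. We compare these numbers with the relative volumes of the coordinate projections,
\[
p_i=\frac{\vol_{n-1}(K|\ve_i^\perp)}{\vol(K)},\qquad1\leq i\leq n.
\]

\begin{lemma}\label{lem:proj}
The coordinates can be numbered so that
\[
\prod_{i>n-k}p_i\geq\prod_{i>n-k}\lambda_i\quad\text{for }1\leq k\leq n,
\]
and so that all chords of $K$ parallel to $\ve_n$ have length at most $1/\lambda_n$.
\end{lemma}

\begin{proof}
Choose linearly independent points $\vz_i\in\lambda_i\D K\cap\Z^n$ and put $L_i=\lin\{\vz_1,\dots,\vz_i\}$, with $L_0=\{\vnull\}$. Then $\inte(\lambda_i\D K)\cap\Z^n\subseteq L_{i-1}$. Number the coordinates so that no leading principal minor of the matrix $(\vz_1,\dots,\vz_n)$ vanishes. Then $E=\lin\{\ve_{n-k+1},\dots,\ve_n\}$ is complementary to $L_{n-k}$, and $\dim(E\cap L_{n-k+j-1})=j-1$ for $1\leq j\leq k$. So the $j$-th minimum of $\D K\cap E$ with respect to $\Z^n\cap E$ is at least $\lambda_{n-k+j}$.

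For $\vy\in K|E^\perp$ let $S_{\vy}=K\cap(\vy+E)$. Since $S_{\vy}-S_{\vy}\subseteq\D K\cap E$, the Brunn--Minkowski inequality and \eqref{eq:minkowski} give
\[
\vol_k(S_{\vy})\leq2^{-k}\vol_k(\D K\cap E)\leq\prod_{i>n-k}\frac1{\lambda_i}.
\]
For $k=1$ this is the claim about chords. Put $q_i(\vy)=\vol_{k-1}(S_{\vy}|\ve_i^\perp)$ for $i>n-k$. The Loomis--Whitney inequality \cite{LW} states that $\vol_k(S_{\vy})^{k-1}\leq\prod_{i>n-k}q_i(\vy)$. Multiplying the two bounds, we get
\[
\vol_k(S_{\vy})\leq\prod_{i>n-k}\bigl(q_i(\vy)/\lambda_i\bigr)^{1/k}.
\]
We integrate over $\vy$ and apply H\"older's inequality. As the integral of $q_i$ is $p_i\vol(K)$, the result is $1\leq\prod_{i>n-k}(p_i/\lambda_i)^{1/k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Number the coordinates as in Lemma~\ref{lem:proj} and put $\lambda_0=0$. From $t^2-1\geq2\log t$ and summation by parts we obtain
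\begin{align*}
\sum_{i=1}^n(p_i^2-\lambda_i^2)&\geq2\sum_{i=1}^n\lambda_i^2\log\frac{p_i}{\lambda_i}\\
&=2\sum_{k=1}^n(\lambda_{n-k+1}^2-\lambda_{n-k}^2)\sum_{i>n-k}\log\frac{p_i}{\lambda_i}\geq0,
\end{align*}
and $\sum_ip_i^2=\sum_i\lambda_i^2$ is possible only if $p_i=\lambda_i$ for all $i$. Let $(\nu_1,\dots,\nu_n)$ be the outer unit normal of $K$, defined almost everywhere on the boundary. The integral of $|\nu_i|$ over the boundary is $2p_i\vol(K)$. The triangle inequality for the integral of the unit vector $(|\nu_1|,\dots,|\nu_n|)$ therefore gives
\[
\frac{\sur(K)}{\vol(K)}\geq2\Bigl(\sum_{i=1}^np_i^2\Bigr)^{1/2}\geq2\Bigl(\sum_{i=1}^n\lambda_i^2\Bigr)^{1/2}.
\]

Suppose that both inequalities are equalities. The first then implies that $|\nu_n|$ is almost everywhere equal to a constant, which is positive. The second implies $p_n=\lambda_n$, so by Lemma~\ref{lem:proj} almost all chords parallel to $\ve_n$ have length $1/\lambda_n$. Since $K$ is closed, so do the chords over the relative boundary of $K|\ve_n^\perp$. For $n\geq2$ these cover a part of the boundary of positive area on which $\nu_n=0$, a contradiction.

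Optimality is shown by the flat boxes of \cite{Henk,HHH}. For $K=[0,\mu]^{n-1}\times[0,1]$ we have $\sur(K)/\vol(K)=2+2(n-1)/\mu$ and $\sum_i\lambda_i^2=1+(n-1)/\mu^2$, and we let $\mu\to\infty$.
\end{proof}

\section{Bounds for the lattice surface area}\label{s:lattice}

We need the subspace concentration property of centered polytopes.

\begin{theorem}[Henk and Linke, \cite{HL}]\label{thm:HL}
Let $P\in\Kgn$ be a polytope with facets $F_j$ and outer normals $\va_j$. For every linear subspace $L$,
\[
\sum_{\va_j\in L}\vol\bigl(\conv(\{\vnull\}\cup F_j)\bigr)\leq\frac{\dim L}{n}\vol(P).
\]
\end{theorem}

The next lemma adapts the argument of \cite{HSW,HHH}. With the positive minima, the constant $1/2$ of the symmetric case \cite{HSW} carries over to all centered polytopes.

\begin{lemma}\label{lem:ratio}
For every rational polytope $P\in\Kgn$,
\[
\frac{\lE_{n-1}(P)}{\vol(P)}\leq\frac12\sum_{i=1}^n\lambda_i^+(P,\Z^n).
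\]
\end{lemma}

\begin{proof}
Let the facet $F_j$ be given by $\ip{\va_j}{\vx}\leq b_j$ with $\va_j\in\Z^n$ primitive, and put
\[
w_j=\frac{\vol\bigl(\conv(\{\vnull\}\cup F_j)\bigr)}{\vol(P)}=\frac{b_j\vol_{n-1}(F_j)}{n\|\va_j\|\vol(P)}.
\]
Then
\[
\frac{\lE_{n-1}(P)}{\vol(P)}=\frac n2\sum_j\frac{w_j}{b_j}=\frac n2\int_0^\infty\sum_{j:\,\lambda b_j<1}w_j\,\dd\lambda.
\]
Let $V(\lambda)$ be the largest subspace in $\pos(\lambda P\cap\Z^n)$. Its codimension is $\#\{i:\lambda_i^+>\lambda\}$. If $\lambda b_j<1$, then by integrality $\ip{\va_j}{\vz}\leq0$ for all $\vz\in\lambda P\cap\Z^n$, and so $\va_j\in V(\lambda)^\perp$. By Theorem~\ref{thm:HL} the integrand is at most $\#\{i:\lambda_i^+>\lambda\}/n$, and the integral of this function is $\sum_i\lambda_i^+/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Lemma~\ref{lem:ratio} and Theorem~\ref{thm:caps}~ii) yield
\[
\lE_{n-1}(P)\leq\frac{(n+1)^n}{2\,n!}\,\sigma_{n-1}\Bigl(\frac1{\lambda_1^+},\dots,\frac1{\lambda_n^+}\Bigr)\leq\frac{(n+1)^n}{2\,n!}\,\sigma_{n-1}\Bigl(\frac1{\lambda_1},\dots,\frac1{\lambda_n}\Bigr).
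\]
For $n\geq2$ the function $\sigma_{n-1}$ is strictly increasing in each positive variable. So equality throughout requires $\lambda_i^+=\lambda_i$ for all $i$, as well as equality in Theorem~\ref{thm:caps}~ii). Then $P$ attains equality in \eqref{eq:main}, and Theorem~\ref{thm:main} shows that it has the stated form.

Conversely, each of the $n+1$ facets of $T_n$ contributes $(n+1)^{n-1}/(n-1)!$ to $2\lE_{n-1}(T_n)$, and $\sigma_{n-1}(1,\dots,1)=n$. Hence $T_n$ attains equality. So do the rational multiples of its unimodular images, since both sides are unimodularly invariant and homogeneous of degree $n-1$.
\end{proof}

\end{document}
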